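\documentclass{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newcommand{\bs}{\backslash}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\fc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\newcommand{\HO}{\mathbb H^2_{\mathbb O}}
\newcommand{\HQ}{\mathbb H^m_{\mathbb H}}

\title{Waists of locally symmetric spaces up to the rank}
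\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the finite volume quotients of an irreducible symmetric space of non-compact type and rank $r\geq 2$ satisfy a linear waist inequality in every codimension $d\leq r$. This was conjectured by Bader and Sauer. The inequality holds for all continuous maps, with no assumption on the injectivity radius. For octonionic hyperbolic manifolds we prove it up to codimension four.

We also enlarge the range of codimensions in which minimal submanifolds are known to have volume linear in the ambient volume. We reach codimension three in the octonionic case, codimensions below $(m-1)/4$ for $\SL_m(\R)$, and the optimal range for $\SO(p,q)$ when $q$ is large compared to $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An expander is a space that cannot be cut in half cheaply, so every real function on it has a large level set. Gromov \cite{Gr10} asked for families of spaces in which the same is true of maps to $\R^d$. For Riemannian manifolds the question is phrased in terms of the following invariant.

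\begin{defn}
The \emph{$d$-waist} of a Riemannian $n$-manifold $M$ is
\[ w_d(M):=\inf_{f}\sup_{y\in\R^d}\cH^{n-d}(f^{-1}(y)),\]
where $\cH^{n-d}$ is the Hausdorff measure and $f$ ranges over all continuous maps $M\to\R^d$. A family of manifolds is a \emph{topological $d$-expander} if $w_d(M)\geq c\vol(M)$ for all its members, with one constant $c>0$.
\end{defn}

One usually restricts to generic or analytic maps. Allowing all continuous maps makes lower bounds stronger.

Throughout, $X=G/K$ is an irreducible symmetric space of non-compact type, of dimension $n$ and rank $r$, and $G$ is the identity component of its isometry group. A \emph{finite volume quotient} is a manifold $M=\Gamma\bs X$, where $\Gamma\subset G$ is a torsion-free lattice. Linear lower bounds on waists descend from finite covers, so they extend to lattices in the full isometry group.

\subsection{Waist inequalities}
Our main theorem proves a conjecture of Bader and Sauer \cite[Conjecture 96]{BS25}.

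\begin{thm}\label{mt-waist}
Suppose $r\geq 2$. There is $c=c(X)>0$ such that every finite volume quotient $M$ of $X$ satisfies
\[ w_d(M)\geq c\vol(M)\qquad\text{for } d=1,\ldots,r.\]
\end{thm}

In rank one, when $G$ has property (T), we go beyond the rank.

\begin{thm}\label{mt-rankone}
The same inequality holds for $X=\HO$ and $d\leq 4$, and for $X=\HQ$, $m\geq2$, and $d\leq 2$.
\end{thm}

\begin{rem}
Fr\k{a}czyk and Lowe \cite{FL24} proved the inequality for compact octonionic hyperbolic manifolds and $d=2$. In \cite{FL26} they extended it to compact quotients for $\SL_m(\R)$ with $d\leq\lfloor m/8\rfloor$, and for the other split groups with $d$ below a constant multiple of the rank. For $\SL_m(\R)$, Theorem \ref{mt-waist} gives $d\leq m-1$. Bader and Sauer \cite{BS24} proved the case $d=2$ for the finite covers of any fixed closed manifold whose fundamental group has property (T). These results concern generic piecewise linear maps or analytic maps.
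\end{rem}

\begin{rem}
Simplicial topological expanders of bounded degree were constructed by Kaufman, Kazhdan and Lubotzky \cite{KKL} and by Evra and Kaufman \cite{EK}. Bader, Bader, Bader and Sauer \cite{BBBS} proved that the cohomology of higher rank lattices with $L^1$-coefficients, without invariant vectors, vanishes below the rank. That theorem concerns linear coefficients, whereas waists require discrete ones, and we do not use it.
\end{rem}

\subsection{Small sets and systoles}
Put $j(X)=r-1$ if $r\geq2$, $j(\HQ)=1$ for $m\geq 2$, and $j(\HO)=3$. The two theorems above cover the range $d\leq j(X)+1$. Their proof also shows that complexes of dimension $j(X)$ can be moved off any small set.

\begin{thm}\label{mt-avoid}
Let $X$ be one of these spaces and let $1\leq j\leq j(X)$. There is $c>0$ with the following property. Let $M$ be a finite volume quotient and let $Z\subset M$ be closed, with $\cH^{n-j}(Z)\leq c\vol(M)$. Then every map from a finite $j$-dimensional complex to $M$ is homotopic to a map into $M\setminus Z$. In particular, if $M$ is compact, every $(n-j)$-cycle supported on $Z$, with any coefficients, is null-homologous in $M$.
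\end{thm}

\subsection{Minimal submanifolds of locally symmetric spaces}
In \cite{FL24,FL26} the waist inequalities are deduced from linear lower bounds on the volume of stationary varifolds, proved for compact $M$ in the same ranges of codimensions. We do not take this route, but we can improve those bounds too.

\begin{thm}\label{mt-stationary}
In each of the cases below there is $c=c(X)>0$ such that every non-zero stationary integral varifold of codimension $d\geq1$ in a finite volume quotient $M$ has mass at least $c\vol(M)$.
\begin{enumerate}
\item $X=\HO$ and $d\leq 3$, or $X=\HQ$, $m\geq 2$, and $d=1$.
\item $X$ is the symmetric space of $\SL_m(\R)$ and $d<(m-1)/4$.
\item $X$ is the symmetric space of $\SO(p,q)$, $2\leq p\leq q$, and $d<\frac{p(q-2)}{p+q-2}$. For $q>p^2-p+2$ this is the whole range $d<p$, which is optimal.
\end{enumerate}
\end{thm}

\subsection{Ideas of the proofs}
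Given a small set $S\subset M$, we move the $j(X)$-skeleton of a triangulation a bounded distance, so that the part which still meets $S$ is much smaller than $S$. As in \cite{FL24}, the gain comes from the spectral gap of $G$.

For \textbf{Theorem \ref{mt-waist}} we map the $(r-1)$-skeleton at random to the Tits building at infinity, which is $(r-2)$-connected, and push each point a distance $R$ towards its image. A simplex then stays near boundedly many flats, so its size grows polynomially in $R$. The correlation with $S$ decays exponentially, and the Lov\'asz local lemma makes all the choices at once. Random cones in finite buildings appear in \cite{Gr10,LMM}, and the connectivity of the building at infinity and of related complexes is behind the vanishing theorems in \cite{Mo,BBBS}.

For \textbf{Theorem \ref{mt-rankone}} we use a volume contracting flow modelled on the natural flow of Connell, McReynolds and Wang \cite{CMW}. Their flow comes from a positive eigenfunction on a quotient of infinite volume. We use a positive eigenfunction on a neighborhood of $S$ instead. In codimension $j(X)$ its gradient flow is only non-expanding, and we add a correction term that makes it contract.

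Iterating these deformations fills small cochains efficiently, a form of the small set expansion of \cite{KKL,EK}. We then run Gromov's filling argument \cite{Gr83,Gr10,DKW}. In the top degree $d=j(X)+1$ small cocycles need not be coboundaries. We fill the fibers anyway, by moving through the target in small steps and shrinking the filling after each step. A similar gain of one codimension is obtained in \cite{BS24} by a different method.

Parts (2) and (3) of \textbf{Theorem \ref{mt-stationary}} use a comparison in the spirit of Heintze and Karcher \cite{HK}. A Gaussian of the distance to a minimal submanifold has small Rayleigh quotient, so it cannot be concentrated on a small set.

\subsection{Comments on the range of codimensions}\label{sec-range}
The standard compact arithmetic quotients for $\SO(p,q)$ contain closed totally geodesic submanifolds of codimension $p=r$, associated with $\SO(p,q-1)$. These lift, with the same volume, to covers of arbitrarily large degree. This is the optimality claimed in Theorem \ref{mt-stationary}(3). For $p=2$ they are complex hypersurfaces in K\"ahler manifolds, so Theorem \ref{mt-avoid} fails in general for $j=r$.

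Two questions are left open. We do not know whether Theorem \ref{mt-waist} can hold for $d>r$. We also expect Theorem \ref{mt-stationary} to hold for all $X$ and all $d<r$, but we prove this only for the spaces in (3) with $q>p^2-p+2$.

\subsection{Outline of the paper}
Section \ref{sec-background} contains background and defines the avoidance property $(A_j)$. Section \ref{sec-FF} gives a substitute for the Federer--Fleming deformation. We prove $(A_{j(X)})$ in higher rank in Section \ref{sec-higher} and in rank one in Section \ref{sec-rankone}. Theorems \ref{mt-waist}, \ref{mt-rankone} and \ref{mt-avoid} are deduced in Section \ref{sec-waist}, and Theorem \ref{mt-stationary} is proved in Section \ref{sec-stationary}. Theorem \ref{mt-waist} does not depend on Sections \ref{sec-rankone} and \ref{sec-stationary}.

\section{Background}\label{sec-background}
The letters $c,C$ denote positive constants which depend only on $X$ and may change from line to line. The letter $M$ always denotes a finite volume quotient, and a tilde denotes a lift.

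\subsection{The size of a set}
For $E\subset M$ let $N_t(E)$ be the open $t$-neighborhood of $E$. The \emph{size} of $E$ is
\[|E|:=\vol N_1(E).\]
It is countably subadditive. For $\rho\leq1$, the Bishop--Gromov inequality in $M$ gives $\vol B(x,2\rho)\leq C\vol B(x,\rho)$ and $\vol B(x,\rho)\leq C\rho^n$, whatever the injectivity radius. Applied at the points of a maximal $2$-separated subset of $E$, it also gives
\begin{equation}\label{eq-growth}
\vol N_t(E)\leq Ce^{Ct}|E|.
\end{equation}
In the same way, for $\rho\leq 1$, a maximal $\rho$-separated subset $\{z_i\}$ of $E$ satisfies
\begin{equation}\label{eq-cover}
E\subset\bigcup_i B(z_i,\rho),\qquad \sum_i\vol B(z_i,\rho)\leq C\vol N_\rho(E).
\end{equation}

\subsection{Spectral gap and decay of matrix coefficients}
We write $\Delta=\tr\Hess$. Let $\lambda(X)$ be the largest number such that
\begin{equation}\label{eq-poincare}
\int_M\|\nabla\varphi\|^2\geq\lambda(X)\left(\int_M\varphi^2-\frac{1}{\vol(M)}\Big(\int_M\varphi\Big)^2\right)
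\end{equation}
for all $M$ and all bounded Lipschitz functions $\varphi$. In rank one we normalize the sectional curvature to have maximum $-1$. Kostant's description of the spherical unitary dual \cite{Ko}, see also \cite{Co}, gives
\begin{equation}\label{eq-kostant}
\lambda(\HQ)\geq 8m\quad(m\geq2),\qquad \lambda(\HO)\geq 96.
\end{equation}

Let $\mathfrak a^+$ be the closed positive Weyl chamber. For $H\in\mathfrak a^+$ and $u\in L^2(M)$ put $A_Hu(\Gamma gK):=\int_Ku(\Gamma gke^HK)\,dk$. Suppose $r\geq2$. By \cite{Oh} there is $\kappa>0$ such that $|\langle e^Hu,v\rangle|\leq Ce^{-\kappa\|H\|}\|u\|\|v\|$ for all $K$-fixed vectors $u,v$ in any unitary representation of $G$ without non-zero invariant vectors. Splitting off the constant part of $u$, we get
\begin{equation}\label{eq-decay}
\|A_Hu\|_2^2\leq\frac{\|u\|_1^2}{\vol(M)}+Ce^{-2\kappa\|H\|}\|u\|_2^2.
\end{equation}

\subsection{The local lemma}
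\begin{lem}\label{lem-LLL}
Consider countably many independent random variables with values in compact metric spaces, and countably many Borel events, each determined by finitely many of the variables. Suppose that each event has probability at most $1/(8D)$ and shares a variable with at most $D$ of the events, itself included. Then for some values of the variables none of the events occurs.
\end{lem}
\begin{proof}
Enlarge each event to an open event in the same variables, of probability at most $1/(4D)$. The Lov\'asz local lemma \cite{Sp} says that finitely many events of probability less than $1/(eD)$, with this dependency bound, can be avoided simultaneously. Now apply Tychonoff's theorem.
\end{proof}

\subsection{Complexes over $M$}
Simplices are closed. A simplicial complex has \emph{degree at most $D$} if each simplex meets at most $D$ simplices. A \emph{complex over $M$} is a countable simplicial complex $P$ with a map $\pi\colon P\to M$, whose restriction to each simplex lifts to a map to $X$ with image of diameter at most $1$. Pulling back $X\to M$ gives a $\Gamma$-cover $\tilde P$ and an equivariant map $\tilde\pi\colon\tilde P\to X$. For $E\subset P$ we put $|E|:=|\pi(E)|$. A map $\phi\colon P\to M$ is an \emph{$R$-deformation} if it has an equivariant lift $\tilde\phi\colon\tilde P\to X$ with $\dist(\tilde\phi,\tilde\pi)\leq R$ everywhere. It is then homotopic to $\pi$ along geodesics.

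For each $M$ we fix a complex $L$ over $M$ as follows. Embed $M$ properly in $\R^{2n+1}$ and let $\pi\colon L\to M$ be an open tubular neighborhood. For $z\in L$ let $s(z)$ be the supremum of the radii $s\leq1$ for which the Euclidean ball $B(z,s)$ lies in the $\pi$-preimage of an embedded ball of radius at most $1/2$. This function is positive and $1$-Lipschitz. The maximal dyadic cubes of diameter at most one tenth of the minimum of $s$ on the cube form a Whitney decomposition of $L$, in which touching cubes have comparable diameters. Coning off the faces in order of dimension triangulates $L$.

Thus $L$ is a connected complex over $M$, it deformation retracts to $M$ along the fibers of $\pi$, and \emph{its degree is bounded in terms of $n$}. We have no bound on the number of simplices over a unit ball, and we will not need one. Write $L^{(j)}$ for the $j$-skeleton.

\begin{defn}\label{def-A}
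The space $X$ has \emph{property $(A_j)$} if for every $\eta>0$ there are $\eps,R>0$ such that the following holds. For every $M$ and every closed $S\subset M$ with $|S|\leq\eps\vol(M)$, there is an $R$-deformation $\phi\colon L^{(j)}\to M$ with
\[|\phi^{-1}(S)|\leq\eta|S|.\]
\end{defn}

By restriction, $(A_j)$ implies $(A_i)$ for $i\leq j$.

\section{A random Federer--Fleming deformation}\label{sec-FF}
Fix $j<n$. The \emph{straight simplex} on an ordered tuple of points of $X$ is obtained by iterated geodesic coning. It lies in every ball containing its vertices, and its faces are straight simplices.

Let $Z\subset M$ be closed. For $x\in M$ let $\theta_Z(x)$ be the probability that the straight simplex on $j+1$ independent uniform points of $B(\tilde x,3)$ meets the preimage $\tilde Z$ of $Z$. Put $I_j(Z):=\int_M\theta_Z$. The \emph{cost} of a ball $B(z,\rho)\subset M$ is $\rho^{-j}\vol B(z,\rho)$.

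\begin{lem}\label{lem-I}
\begin{enumerate}
\item If $Z$ is covered by countably many balls of radii at most $1$, then $I_j(Z)$ is at most $C$ times their total cost. In particular $I_j(Z)\leq C\cH^{n-j}(Z)$.
\item If closed sets $Z_i$ decrease to $Z$, then $I_j(Z_i)\to I_j(Z)$.
\end{enumerate}
\end{lem}
\begin{proof}
Normalize the invariant measure on $\Gamma\bs G$ to have mass $\vol(M)$. For every $x\in X$, the map $\Gamma g\mapsto\Gamma gx$ pushes it to the volume of $M$. Let $\Sigma$ be the random straight simplex with vertices in the $3$-ball about the base point $K$. Then $I_j(Z)$ is the expected measure of $\{\Gamma g: g\Sigma\cap\tilde Z\neq\emptyset\}$.

The simplex $\Sigma$ is a $C$-Lipschitz image of $[0,1]^j$, so it is covered by $C\rho^{-j}$ balls of radius $\rho$. Hence the set of $\Gamma g$ for which the projection of $g\Sigma$ meets $B(z,\rho)$ has measure at most $C\rho^{-j}\vol B(z,2\rho)$. Summing over the cover proves the first assertion. The second follows because a ball of radius $\rho$ costs at most $C\rho^{n-j}$.

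A compact set meeting every $\tilde Z_i$ meets $\tilde Z$. So (2) follows from dominated convergence.
\end{proof}

\begin{lem}\label{lem-FF}
Let $P$ be a complex over $M$ of dimension at most $j$ and degree at most $D$. Let a closed set $Z_\sigma\subset M$ be given for each simplex $\sigma$. There is a $2$-deformation $\phi\colon P\to M$ such that, for every $\sigma$,
\[\phi(\sigma)\cap Z_\sigma\neq\emptyset\quad\Longrightarrow\quad\theta_{Z_\sigma}\geq c/D\ \text{ on } N_1(\pi(\sigma)).\]
In particular, if all $Z_\sigma$ are equal to $Z$, then $|\phi^{-1}(Z)|\leq CD\,I_j(Z)$.
\end{lem}
\begin{proof}
Order the vertices of $P$. Send each vertex $v$ of $\tilde P$ to a uniform point of the closed unit ball about $\tilde\pi(v)$, equivariantly, and independently for different orbits. Extend by straight simplices. This defines a random $2$-deformation $\phi$.

Let $B_\sigma$ be the event that $\phi(\sigma)$ meets $Z_\sigma$. If $\tilde x\in N_1(\tilde\pi(\tilde\sigma))$, then the unit balls used for the vertices of $\tilde\sigma$ lie in $B(\tilde x,3)$. Comparing densities gives $\mathbb P(B_\sigma)\leq C\theta_{Z_\sigma}(x)$. By Lemma \ref{lem-LLL} we can avoid all the events $B_\sigma$ of probability at most $1/(8D)$.
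\end{proof}

\section{Random apartments in higher rank}\label{sec-higher}

\begin{prop}\label{prop-higher}
If $r\geq2$, then $X$ has property $(A_{r-1})$.
\end{prop}

\subsection{The building at infinity}
We recall some standard facts, see \cite{Eb}. The visual boundary $\partial X$ is a spherical building of dimension $r-1$. For $x\in X$ there is a unique probability measure $\nu_x$ on the compact space of chambers which is invariant under the stabilizer of $x$. We have $\nu_y\leq C\nu_x$ when $\dist(x,y)\leq2$. Almost every chamber is opposite to a given one, and two opposite chambers lie in a unique apartment. The next lemma is the usual proof of the Solomon--Tits theorem.

\begin{lem}\label{lem-ST}
A finite union of apartments which contain a common chamber $\fc$ is $(r-2)$-connected.
\end{lem}
\begin{proof}
Remove from each apartment the open chamber opposite to $\fc$. What remains contains no antipode of the barycenter of $\fc$, and it contracts to this barycenter along the unique Tits geodesics. So the union is obtained from a contractible complex by attaching $(r-1)$-cells.
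\end{proof}

\subsection{Proof of Proposition \ref{prop-higher}}
Let $R\geq 1$ and $\eps>0$, to be chosen at the end, and let $S$ be closed with $|S|\leq\eps\vol(M)$. Let $D=D(n)$ bound the degree of $L$.

\emph{Step 1: random subcomplexes of the building.} For each simplex $\sigma$ of $\tilde L^{(r-1)}$ choose a point $x_\sigma\in\tilde\pi(\sigma)$ and a random chamber $\fc_\sigma$ with law $\nu_{x_\sigma}$. We do this equivariantly, and independently for different orbits. Distinct faces of a simplex lie in different orbits.

Define $\Omega_\sigma\subset\partial X$ by induction on the dimension. For a vertex put $\Omega_\sigma=\fc_\sigma$. Otherwise, $\fc_\sigma$ is almost surely opposite to every chamber $\fc$ of $\bigcup_{\tau\subsetneq\sigma}\Omega_\tau$. In that case let $\Omega_\sigma$ be the union, over these $\fc$, of the apartments containing $\fc_\sigma$ and $\fc$. The set $\Omega_\sigma$ consists of at most $C$ chambers, it contains $\Omega_\tau$ for $\tau\subset\sigma$, and it is a $G$-equivariant function of $(\fc_\tau)_{\tau\subseteq\sigma}$.

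Let $x\in N_1(\tilde\pi(\sigma))$. We claim that for every Borel set $\mathcal E$ of chambers
\begin{equation}\label{eq-chamber}
\mathbb P(\Omega_\sigma\text{ contains a chamber from }\mathcal E)\leq C\nu_x(\mathcal E).
\end{equation}
Suppose first that all $\fc_\tau$, $\tau\subseteq\sigma$, have law $\nu_x$. The expected number of chambers of $\Omega_\sigma$ in $\mathcal E$ is then a measure in $\mathcal E$, of mass at most $C$, invariant under the stabilizer of $x$. So it is at most $C\nu_x(\mathcal E)$. Since $\dist(x,x_\tau)<2$, the true joint law is at most $C$ times the one just considered. This proves \eqref{eq-chamber}.

\emph{Step 2: the deformation.} Suppose that all the $\Omega_\sigma$ are defined. By Lemma \ref{lem-ST} and induction on skeleta, there is an equivariant continuous map $\Xi\colon\tilde L^{(r-1)}\to\partial X$ with $\Xi(\sigma)\subset\Omega_\sigma$ for all $\sigma$. This is where the dimension $r-1$ is used. Let $\tilde\phi(z)$ be the point at distance $R$ along the ray from $\tilde\pi(z)$ to $\Xi(z)$. This defines an $R$-deformation $\phi$.

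Let $\Sigma(x,\fc)$ be the set of points at distance $R$ along the rays from $x$ to the points of $\fc$. The distance between asymptotic rays is non-increasing, so the Hausdorff distance between $\Sigma(x,\fc)$ and $\Sigma(y,\fc)$ is at most $\dist(x,y)$. Let $B_\sigma$ be the event that $\Omega_\sigma$ is undefined or contains a chamber $\fc$ with $\dist(\Sigma(x_\sigma,\fc),\tilde S)\leq1$. It depends only on the orbit of $\sigma$. If $B_\sigma$ does not occur, then $\tilde\phi(\sigma)$ misses $\tilde S$, whatever the choice of $\Xi$.

\emph{Step 3: the probability of $B_\sigma$.} Choose a $1$-dense subset $\mathcal N$ of $\{H\in\mathfrak a^+:\|H\|=R\}$ with at most $CR^{r-1}$ elements. Put
\[u:=1_{N_4(S)},\qquad U:=\sum_{H\in\mathcal N}A_Hu.\]
Let $x=gK\in N_1(\tilde\pi(\sigma))$, and let $\fc_0$ be the chamber defined by $\mathfrak a^+$. A chamber with law $\nu_x$ has the form $\fc=gk\fc_0$ with $k$ uniform in $K$, and
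\[\Sigma(x,\fc)=\{gke^HK: H\in\mathfrak a^+,\ \|H\|=R\}.\]
If $\dist(\Sigma(x_\sigma,\fc),\tilde S)\leq1$, then $\dist(\Sigma(x,\fc),\tilde S)<3$, so $gke^HK\in N_4(\tilde S)$ for some $H\in\mathcal N$. By \eqref{eq-chamber},
\begin{equation}\label{eq-bad}
\mathbb P(B_\sigma)\leq CU(\Gamma x)\qquad\text{for all }x\in N_1(\tilde\pi(\sigma)).
\end{equation}

\emph{Step 4: conclusion.} Call a simplex of $L^{(r-1)}$ \emph{exceptional} if $\mathbb P(B_\sigma)>1/(8D)$ for its lifts $\sigma$. Apply Lemma \ref{lem-LLL} with one event for each simplex. We take $B_\sigma$ if the simplex is not exceptional, and the null event that $\Omega_\sigma$ is undefined if it is. Two events share a variable only when their simplices meet.

We obtain an $R$-deformation $\phi$ such that $\phi^{-1}(S)$ is contained in the union of the exceptional simplices. By \eqref{eq-bad}, $U\geq c$ on the $1$-neighborhood of the image of this union. Chebyshev's inequality, \eqref{eq-decay} and \eqref{eq-growth} give
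\[|\phi^{-1}(S)|\leq C\|U\|_2^2\leq CR^{2r-2}\left(\eps+e^{-2\kappa R}\right)|S|.\]
Given $\eta$, take $R$ large and then $\eps$ small. \qed

\section{Plurisuperharmonic functions in rank one}\label{sec-rankone}
In this section $X$ is $\HQ$, $m\geq2$, or $\HO$. We put $j=j(X)$ and $k=n-j$. In both cases the division algebra has dimension $2j+2$, the volume entropy is $n+2j$, and \eqref{eq-kostant} reads $\lambda(X)\geq 2jn$. We write $\tr_W$ for the trace of a bilinear form on a subspace $W$, and $\dv_WY:=\tr_W\nabla Y$.

\subsection{Hessians of positive eigenfunctions}
A unit vector $\xi\in T_xX$ lies on a unique quaternionic or octonionic line. Let $P_\xi$ be the orthogonal projection onto this line. A Busemann function $b$ with gradient $\xi$ satisfies
\begin{equation}\label{eq-busemann}
\Hess b=I+P_\xi-2\,\xi\otimes\xi.
\end{equation}
The number $\|P_\zeta\xi\|$ depends only on the lines of the unit vectors $\xi$ and $\zeta$. In the quaternionic case this holds because $P_\zeta$ commutes with scalars. In the octonionic case $K$ is transitive on lines, so we may assume that $\zeta\in\mathbb O\oplus0$. The claim is then clear, as the lines are $0\oplus\mathbb O$ and the graphs $\{(u,au):u\in\mathbb O\}$.

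Let $\Pi$ be the orthogonal projection from symmetric tensors onto the span of all the $P_\zeta$. It is $G$-invariant, hence parallel. It fixes $I$, which is a multiple of the average of the $P_\zeta$. By the previous paragraph $\langle P_\xi,P_\zeta\rangle=(2j+2)\langle\xi\otimes\xi,P_\zeta\rangle$ for all $\zeta$, so
\begin{equation}\label{eq-Pi}
P_\xi=(2j+2)\,\Pi(\xi\otimes\xi).
\end{equation}
For a positive smooth function $w$ define, using the Hilbert--Schmidt norm,
\[\Psi[w]:=\left\|\frac{2j+2}{n(n-2j)}\left(\frac{\Pi(\Hess w)}{w}+nI\right)\right\|^2.\]

\begin{lem}\label{lem-global}
There are $t,c>0$ such that every positive solution of $\Delta w+2jn\,w=0$ on $X$ satisfies
\[\tr_W\Hess\big(\log w+t\Psi[w]\big)\leq-c\]
for every tangent $k$-plane $W$.
\end{lem}
\begin{proof}
By homogeneity we may work at one point $x$ and assume $w(x)=1$. Let $b_z$, $z\in\partial X$, be the Busemann functions vanishing at $x$. By the theorem of Furstenberg and Karpelevich (see \cite{GJT}), the solutions in question are the functions $w=\int e^{-nb_z}d\mu(z)$, where $\mu$ is a probability measure on $\partial X$. At any point of $X$, write $\xi=\nabla b_z$ and let $\E$ be the average in $z$ with respect to $w^{-1}e^{-nb_z}d\mu(z)$. By \eqref{eq-busemann},
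\[\frac{\Hess w}{w}=n\,\E\big[(n+2)\,\xi\otimes\xi-I-P_\xi\big].\]
Together with \eqref{eq-Pi}, this gives
\begin{equation}\label{eq-Psi}
\Psi[w]=\|\E P_\xi\|^2=2j+2-\tfrac12\,\E\|P_\xi-P_{\xi'}\|^2,
\end{equation}
where $\xi'$ is an independent copy of $\xi$.

Let $N=W^\perp$, so that $\dim N=j$. Subtracting the trace on $N$ from the full trace $-2jn$ of $\Hess w/w$, we find
\[\tr_W\Hess\log w=-n\,\E\big[(n+2)\|\xi^N\|^2+\tr_N(I-P_\xi)\big]-n^2\|\E\,\xi^W\|^2\leq0.\]
Here superscripts denote orthogonal projections.

Suppose that equality holds at $x$. Then $\E\xi=0$, and almost surely the line of $\xi$ contains $N$. So $\xi$ lies almost surely on one line $\ell$, it is not almost surely constant, and $\ell^\perp\subset W$. We claim that in this case $\tr_W\Hess\Psi[w]<0$.

Since $P_\xi=P_{\xi'}$ at $x$, formula \eqref{eq-Psi} gives
\[\Hess\Psi[w](v,v)=-\E\|\nabla_vP_\xi-\nabla_vP_{\xi'}\|^2\leq0\qquad\text{for all }v\in T_xX.\]
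Take a unit vector $v\in\ell^\perp$. For a Busemann function with gradient $\xi\in\ell$ at $x$, we have $\nabla_v\xi=v$. Hence
\[\nabla_vP_\xi=(2j+2)\,\Pi(v\otimes\xi+\xi\otimes v)=:T(\xi),\]
which is linear in $\xi\in\ell$. Differentiating $P_\xi\xi=\xi$ gives $T(\xi)\xi=v$ for every unit $\xi\in\ell$, so $T$ is injective. Therefore $\Hess\Psi[w](v,v)=-\E\|T(\xi-\xi')\|^2<0$, which proves the claim.

The pairs $(\mu,W)$ form a compact space, on which $\tr_W\Hess\log w$ and $\tr_W\Hess\Psi[w]$ are continuous. The first function is non-positive, and the second is negative wherever the first vanishes. The lemma follows by taking $t$ small.
\end{proof}

\begin{prop}\label{prop-field}
There is $c>0$ such that for every $T>0$ there is $\eps>0$ with the following property. If $S\subset M$ and $|S|\leq\eps\vol(M)$, then $M$ carries a smooth vector field $Y$ with $\|Y\|\leq1$ such that on $N_T(S)$
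\[\|\nabla Y\|\leq1,\qquad\|\nabla^2Y\|\leq1,\qquad\dv_WY\leq-c\ \text{ whenever }\dim W\geq k.\]
\end{prop}
\begin{proof}
We first make Lemma \ref{lem-global} local. There are $0<\lambda<2jn$ and $R_0\geq1$ such that, for every positive solution of $\Delta w+\lambda w=0$ on a ball $B(x,R_0)\subset X$, the function $F=\log w+t\Psi[w]$ satisfies $\tr_W\Hess F\leq-c/2$ for all $k$-planes $W\subset T_xX$. Otherwise, take counterexamples $w_i$ with $\lambda_i\to2jn$, $R_i\to\infty$ and $w_i(x)=1$. By the Harnack inequality and elliptic estimates, a subsequence converges in $C^\infty_{\rm loc}$ to a positive solution on $X$ which contradicts Lemma \ref{lem-global}. The same estimates bound the first three derivatives of $F$ at $x$ by $C$.

Let $\mathcal U=N_{T+R_0+1}(S)$. If $\eps$ is small, then $\vol(\mathcal U)\leq(1-\frac{\lambda}{2jn})\vol(M)$ by \eqref{eq-growth}. By \eqref{eq-poincare} and the Cauchy--Schwarz inequality, $\int\|\nabla\varphi\|^2\geq\lambda\int\varphi^2$ for all $\varphi\in C_c^\infty(\mathcal U)$. A connected open Riemannian manifold on which this inequality holds carries a positive solution of $\Delta w+\lambda w=0$ \cite[Theorem 2.1]{Su}. Choose one on each component of $\mathcal U$.

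The first paragraph applies to the lift of $w$ at every point over $N_{T+1}(S)$. Let $Y$ be $C^{-1}\nabla F$ times a cutoff function equal to $1$ on $N_T(S)$ and supported in $N_{T+1}(S)$. This proves the inequality for $\dim W=k$. For larger $W$, average over the $k$-planes in $W$.
\end{proof}

\subsection{Contracting a small set}
The covering argument below follows Douady and Oesterl\'e \cite{DO}, with a correction for the thin part of $M$.

\begin{prop}\label{prop-rankone}
The space $X$ has property $(A_j)$.
\end{prop}
\begin{proof}
Let $Y$ be given by Proposition \ref{prop-field}, for a value of $T$ chosen below, and let $\Phi$ be its flow at time $t_0$. We claim that $t_0$ and $\rho_0\leq1/3$ can be chosen, depending only on $X$, so that the following holds. If $\rho\leq\rho_0$ and $B(z,t_0+1)\subset N_T(S)$, then $\Phi(B(z,\rho))$ is covered by balls of radius at most $\rho$ whose total cost is at most half the cost of $B(z,\rho)$.

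Let $s_1\geq\dots\geq s_n$ be the singular values of the differential of $\Phi$ at $z$. They lie in $[e^{-t_0},e^{t_0}]$. The logarithmic derivative of $k$-volume along the flow is $\dv_WY$, so $s_1\cdots s_k\leq e^{-ct_0}$. Put $\rho':=s_k\rho\leq\rho$ and
\[E:=N_{\rho'}\big(\tilde\Phi(B(\tilde z,3\rho))\big)\subset X.\]
The second derivatives of $\tilde\Phi$ on $B(\tilde z,1)$ are bounded in terms of $t_0$. Take $\rho_0$ small in terms of $t_0$. By Taylor's formula in normal coordinates, $E$ lies in a unit ball and in a box with half-sides $3s_i\rho+2\rho'\leq5\max(s_i,s_k)\rho$. Hence
\[\vol(E)\leq Ce^{-ct_0}\rho^k(\rho')^j,\]
with $C$ independent of $t_0$.

Let $\mu$ be the number of $\gamma\in\Gamma$ with $\dist(\gamma\tilde z,\tilde z)<2\rho$. A point of $B(z,\rho)$ has at most $\mu$ lifts in $B(\tilde z,\rho)$, so $\vol B(z,\rho)\geq c\rho^n/\mu$. By equivariance of $\tilde\Phi$, a point of $N_{\rho'}(\Phi(B(z,\rho)))$ has at least $\mu$ lifts in $E$. So \eqref{eq-cover} gives a cover of $\Phi(B(z,\rho))$ by balls of radius $\rho'$ of total cost at most
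\[C(\rho')^{-j}\vol(E)/\mu\leq Ce^{-ct_0}\rho^{-j}\vol B(z,\rho).\]
The claim follows by taking $t_0$ large.

Let $l\geq1$ be an integer and take $T=lt_0+2$. By \eqref{eq-cover}, $S$ is covered by balls of radius $\rho_0$ of total cost at most $C|S|$. Apply the claim $l$ times, each time discarding the balls which miss the current image of $S$. Since $\|Y\|\leq1$, the remaining balls satisfy the hypothesis of the claim. Lemma \ref{lem-I} now gives $I_j(\Phi^l(S))\leq C2^{-l}|S|$.

By Lemma \ref{lem-FF} there is a $2$-deformation $\psi\colon L^{(j)}\to M$ with $|\psi^{-1}(\Phi^l(S))|\leq C2^{-l}|S|$. Then $\phi=\Phi^{-l}\circ\psi$ is a $T$-deformation with $|\phi^{-1}(S)|\leq C2^{-l}|S|$. Given $\eta$, take $l$ large.
\end{proof}

\section{Filling small cochains and waists}\label{sec-waist}
By Propositions \ref{prop-higher} and \ref{prop-rankone}, property $(A_j)$ holds for $0\leq j\leq j(X)$. In this section $j$ lies in that range.

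\subsection{Moving a skeleton off a small set}
\begin{lem}\label{lem-cellular}
There are $\eps_0,R>0$ such that for every subcomplex $S\subset L$ with $|S|\leq\eps_0\vol(M)$ there are a subcomplex $S'\subset L^{(j)}$ and a cellular homotopy $h\colon L^{(j)}\times[0,1]\to L$, from the inclusion to a map $\phi\colon L^{(j)}\to L^{(j)}$, satisfying
\begin{enumerate}
\item $\phi^{-1}(S)\subset S'$ and $|S'|\leq\frac12|S|$,
\item $\pi(h(\sigma\times[0,1]))\subset N_R(\pi(\sigma))$ for every simplex $\sigma$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $S^+$ be the closed $1$-neighborhood of $\pi(S)$. Apply $(A_j)$ to $S^+$ to get $\phi_0\colon L^{(j)}\to M\subset L$. Let $S'$ be the union of the simplices of $L^{(j)}$ meeting $\phi_0^{-1}(S^+)$. By \eqref{eq-growth} we have $|S'|\leq C\eta|S|$, and we take $\eta=1/(2C)$.

The inclusion is homotopic to $\phi_0$, first along the fibers of $\pi$ and then along geodesics of bounded length. Apply cellular approximation to $\phi_0$, and then to the resulting homotopy relative to its ends. This can be done keeping the image of each cell in the smallest subcomplex containing its original image. Property (2) follows. A simplex which meets $S$ projects into $S^+$, so $\phi(\sigma)$ misses $S$ whenever $\phi_0(\sigma)$ misses $S^+$. This gives (1).
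\end{proof}

\begin{proof}[Proof of Theorem \ref{mt-avoid}]
Lemmas \ref{lem-I} and \ref{lem-FF} give a $2$-deformation $\psi\colon L^{(j)}\to M$ and a subcomplex $S_0\supset\psi^{-1}(Z)$ with $|S_0|\leq C\cH^{n-j}(Z)$. If $c$ is small, we can apply Lemma \ref{lem-cellular} repeatedly. We get self-maps $\phi_i$ of $L^{(j)}$ and subcomplexes $S_i$ with $\phi_i^{-1}(S_{i-1})\subset S_i$ and $|S_i|\leq2^{-i}|S_0|$.

A map from a finite $j$-complex to $M$ factors, up to homotopy, through the restriction of $\pi$ to a finite subcomplex $L_0\subset L^{(j)}$. The sizes of the points of $L_0$ are bounded below, so $L_0$ misses $S_i$ for large $i$. Then $\psi\circ\phi_1\circ\dots\circ\phi_i$ is homotopic to $\pi$ and maps $L_0$ into $M\setminus Z$.

If $M$ is compact, apply this to the $j$-skeleton of a triangulation of $M$. The Poincar\'e dual of a cycle supported on $Z$ then restricts to zero on the $j$-skeleton. This restriction is injective on $H^j$, also with coefficients twisted by the orientation.
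\end{proof}

\subsection{A filling inequality}
Let $C^j(L)$ be the group of all simplicial cochains with coefficients in a fixed abelian group, with $C^{-1}(L)=0$. The support of $\beta\in C^j(L)$ is the union of the simplices on which it is non-zero. We write $|\beta|$ for the size of the support.

\begin{prop}\label{prop-filling}
There is $C_0=C_0(X)$ such that for every $\beta\in C^j(L)$ with $|\beta|\leq\eps_0\vol(M)$ there is $\gamma\in C^{j-1}(L)$ with
\[|\gamma|\leq C_0|\beta|\qquad\text{and}\qquad|\beta-\delta\gamma|\leq C_0|\delta\beta|.\]
In particular, if $\beta$ is a cocycle, then $\beta=\delta\gamma$.
\end{prop}
\begin{proof}
Apply Lemma \ref{lem-cellular} to the support of $\beta_0:=\beta$. On chains we get operators with $\partial h+h\partial=\mathrm{id}-\phi$. Put $\gamma_0:=\beta_0\circ h$ and
\[\beta_1:=\beta_0-\delta\gamma_0=\beta_0\circ\phi+(\delta\beta)\circ h.\]
The lemma and \eqref{eq-growth} give a constant $C_1$ with
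\[|\gamma_0|\leq C_1|\beta_0|,\qquad|\beta_1|\leq\tfrac12|\beta_0|+C_1|\delta\beta|.\]
Note that $\delta\beta_1=\delta\beta$. Repeat this step as long as $|\beta_i|>4C_1|\delta\beta|$. Then $|\beta_{i+1}|\leq\frac34|\beta_i|$, so $\sum_i|\gamma_i|\leq4C_1|\beta|$.

If the process stops, take $\gamma=\sum_i\gamma_i$. Suppose it does not. Every simplex has positive size, so it lies in the support of only finitely many $\beta_i$ and $\gamma_i$. The same sum is therefore well defined, and $\beta=\delta\gamma$.
\end{proof}

\subsection{Proof of Theorems \ref{mt-waist} and \ref{mt-rankone}}
Let $1\leq d\leq j(X)+1$. We use coefficients in $\mathbb F_2$. Suppose that $f\colon M\to\R^d$ is continuous and that all its fibers have $\cH^{n-d}$-measure at most $\eps\vol(M)$. We will reach a contradiction when $\eps>0$ is small in terms of $X$. After composing with a homeomorphism, we may assume that $f(M)\subset(-1,1)^d$. Put $Q=[-2,2]^d$.

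\emph{Step 1: from fibers to cochains.} By Lemma \ref{lem-I}, every $y\in Q$ has a closed neighborhood whose preimage $Z$ satisfies $I_d(Z)\leq C\eps\vol(M)$. So a fine standard triangulation of $Q$, whose degree is bounded in terms of $d$, satisfies
\[I_d(f^{-1}(\tau))\leq C\eps\vol(M)\qquad\text{for every simplex }\tau\subset Q.\]

Let $P$ be the $d$-skeleton of the product cell structure on $L\times Q$. Triangulate it in the usual way, using orderings of the vertices of the two factors. Through the projection to $L$, it becomes a complex over $M$ of degree at most $C$. For a $d$-simplex $s$ of a $d$-cell $\sigma\times\tau$ put $Z_s=f^{-1}(\tau)$, and for the other simplices put $Z_s=\emptyset$. Let $\phi\colon P\to M$ be given by Lemma \ref{lem-FF}, with $j=d$. Define
\[g(z,y):=y-f(\phi(z,y))\]
on $P$, and extend $g$ continuously to $L\times Q$.

Let $P_0$ be the union of the closed cells of $P$ on which $g$ has no zero. It contains all cells of $P$ over $\partial Q$. Pull back the generator of $H^d(\R^d,\R^d\setminus\{0\})$ by $g$, and represent the result by a cellular cocycle $\omega$ of the pair $(L\times Q,P_0)$. Setting $F(\tau)(\sigma):=\omega(\sigma\times\tau)$ defines linear maps $F\colon C_i(Q)\to C^{d-i}(L)$. They have the following properties.
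\begin{enumerate}
\item[(a)] $\delta F(\tau)=F(\partial\tau)$, and $F(\tau)=0$ for $\tau\subset\partial Q$.
\item[(b)] $F([Q])$ is the constant $0$-cochain $1$, where $[Q]$ is the sum of the $d$-simplices.
\item[(c)] $|F(\tau)|\leq\alpha:=C\eps\vol(M)$ for every simplex $\tau$.
\end{enumerate}
Property (a) holds because $\omega$ is a relative cocycle. For a vertex $v$ of $L$, the homotopy $y-tf(\phi(v,y))$, $0\leq t\leq1$, has no zero on $\partial Q$. So $g(v,\cdot)$ has degree one, which gives (b). If $F(\tau)(\sigma)\neq0$, then $g$ has a zero in some $d$-simplex $s$ of $\sigma\times\tau$, and so $\phi(s)$ meets $f^{-1}(\tau)$. Since $s$ projects onto $\sigma$, we get $\theta_{f^{-1}(\tau)}\geq c$ on $N_1(\pi(\sigma))$. Markov's inequality gives (c).

\emph{Step 2: filling the fibers over vertices.} We claim that for every vertex $y$ of $Q$ there is $H(y)\in C^{d-1}(L)$ with
\[\delta H(y)=F(y),\qquad|H(y)|\leq C_0\alpha.\]
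For $y\in\partial Q$ take $H(y)=0$. Suppose that $H(y)$ has been found and that an edge $e$ joins $y$ to a new vertex $y'$. The cochain $\beta=H(y)+F(e)$ satisfies $\delta\beta=F(y')$ and $|\beta|\leq(C_0+1)\alpha$. If $\eps$ is small, Proposition \ref{prop-filling} applies in degree $d-1$. It gives $H(y'):=\beta+\delta\gamma$ with
\[|H(y')|\leq C_0|F(y')|\leq C_0\alpha.\]
The bound has not grown, so the claim follows from the connectedness of $Q$.

\emph{Step 3: higher simplices.} For $i$-simplices $\tau$ with $1\leq i\leq d$, we construct by induction $H(\tau)\in C^{d-i-1}(L)$ with
\[\delta H(\tau)=F(\tau)+H(\partial\tau),\qquad|H(\tau)|\leq C\alpha,\]
and with $H(\tau)=0$ for $\tau\subset\partial Q$. By (a) and the induction hypothesis, $F(\tau)+H(\partial\tau)$ is a cocycle of size at most $C\alpha$. Its degree is $d-i\leq j(X)$, so Proposition \ref{prop-filling} provides $H(\tau)$ if $\eps$ is small. There are only $d$ stages, so the constants depend only on $X$.

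For $i=d$ we have $H(\tau)\in C^{-1}(L)=0$, that is, $F(\tau)=H(\partial\tau)$. Summing over the $d$-simplices gives $F([Q])=H(\partial[Q])=0$. This contradicts (b). \qed

\section{Stationary varifolds and the spectral gap}\label{sec-stationary}
Let $V$ be a non-zero stationary integral varifold of codimension $d<n$ in $M$, with support $S$. Stationarity means that $\int\dv_WY\,dV(x,W)=0$ for compactly supported vector fields $Y$. We may assume that the mass $\mathbf M(V)$ is finite.

By the local monotonicity formula \cite{Si}, the lift of $V$ has mass at least $c$ in $B(\tilde x,2)$ for every $x\in N_1(S)$. Integrating over $x\in M$ gives
\begin{equation}\label{eq-mass}
|S|\leq C\,\mathbf M(V).
\end{equation}
It is therefore enough to show that $|S|\geq c\vol(M)$.

\subsection{A Gaussian test function}
\begin{prop}\label{prop-gauss}
Write $\Ric=-a\langle\cdot,\cdot\rangle$ on $X$. If $da<\lambda(X)$, then $|S|\geq c\vol(M)$.
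\end{prop}
\begin{proof}
We use the following maximum principle. If $h$ is smooth and $h|_{\tilde S}$ has a local maximum at $y_0$, then $\tr_W\Hess h\leq0$ for some $(n-d)$-plane $W\subset T_{y_0}X$. Indeed, suppose that all these traces are positive. Subtracting $\dist(y_0,\cdot)^4$, we make the maximum strict. Let $\chi\geq0$ be smooth and non-decreasing, positive at $h(y_0)$, and zero below a slightly smaller value. Near $y_0$, the field $\chi(h)\nabla h$ has compact support on $\tilde S$ and gives a positive first variation, which is impossible.

Put $w:=\exp(-\frac a2\dist(\cdot,S)^2)$. We claim that
\begin{equation}\label{eq-subsolution}
\Delta w\geq-da\,w
\end{equation}
in the viscosity sense. Work in $X$, and let a smooth function $e^{-au}$ touch $w$ from above at $x_0$. Let $y_0$ be a point of $\tilde S$ nearest to $x_0$, at distance $\rho$. Then
\[u(x)\leq\tfrac12\dist(x,y)^2\qquad\text{for $y\in\tilde S$ and $x$ near $x_0$},\]
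with equality at $(x_0,y_0)$. In particular $\|\nabla u(x_0)\|=\rho$.

Let $\gamma\colon[0,1]\to X$ be the geodesic from $y_0$ to $x_0$, and identify the tangent spaces along it by parallel transport. The quadratic form $\mathcal K(v)=-\langle R(v,\gamma')\gamma',v\rangle$ is constant along $\gamma$ and non-negative, and its trace is $a\rho^2$. For a unit vector $v$ and a function $\zeta$, let $E(s)$ be the energy of the path $t\mapsto\exp_{\gamma(t)}(s\zeta(t)v)$. It is at least half the squared distance between the endpoints, with equality at $s=0$, and
\[E''(0)=\int_0^1\big(\zeta'^2+\zeta^2\mathcal K(v)\big)\,dt.\]
Taking $\zeta(t)=t$ gives $\Hess u(v,v)\leq1+\mathcal K(v)$ at $x_0$.

Next put $x(y)=\exp_{x_0}(\exp_{y_0}^{-1}y)$, and apply the maximum principle to $h(y)=u(x(y))-\frac12\dist(x(y),y)^2$. Taking $\zeta=1$ gives $\Hess h(v,v)\geq\Hess u(v,v)-\mathcal K(v)$. Hence $\tr_W\Hess u\leq\tr_W\mathcal K$ for some $W$ of codimension $d$. Using the previous bound on $W^\perp$, we get $\Delta u(x_0)\leq d+a\rho^2$. Therefore
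\[\Delta e^{-au}=(a^2\rho^2-a\Delta u)\,e^{-au}\geq-da\,e^{-au}\qquad\text{at }x_0.\]
This proves \eqref{eq-subsolution}.

Viscosity subsolutions of linear elliptic equations with smooth coefficients are distributional subsolutions \cite{Is}. The function $w$ is bounded and Lipschitz, and $M$ is complete of finite volume. So we may integrate \eqref{eq-subsolution} against $w$, which gives $\int\|\nabla w\|^2\leq da\int w^2$. By \eqref{eq-poincare},
\[\Big(\int_M w\Big)^2\geq\Big(1-\frac{da}{\lambda(X)}\Big)\vol(M)\int_M w^2.\]
Finally, $\int w^2\geq e^{-a}|S|$, while \eqref{eq-growth} gives $\int w\leq\sum_{i\geq0}e^{-ai^2/2}\vol N_{i+1}(S)\leq C|S|$.
\end{proof}

\subsection{Explicit spectral gaps}
We obtain the bounds we need from a Bochner formula of Matsushima's type \cite{Ma}. Let $E_{ij}$ denote the elementary matrices. For $\SO(p,q)$ put $X_{ij}=E_{i,p+j}+E_{p+j,i}$, where $i\leq p$ and $j\leq q$, and normalize the metric so that these are orthonormal. For $\SL_m(\R)$ use the trace form, and put $X_{ij}=\frac12(E_{ij}+E_{ji})$ for all $i,j\leq m$, taken modulo scalars. In both cases $\sum_{i,j}X_{ij}^2$ acts as $\Delta$ on right $K$-invariant functions. Multiplying matrices gives
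\begin{equation}\label{eq-brackets}
\sum_{k,l}[[X_{kl},X_{ij}],X_{kl}]=-aX_{ij},\qquad\sum_{i,l}[[X_{il},X_{ij}],X_{kl}]=-bX_{kj}.
\end{equation}
Here $(a,b)=(p+q-2,\,p(q-1))$ in the first case and $(a,b)=(m,\,m(m+2)/4)$ in the second. The first identity says that $\Ric=-a\langle\cdot,\cdot\rangle$.

\begin{lem}\label{lem-gap}
We have $\lambda(X)\geq p(q-2)$ for $\SO(p,q)$ with $2\leq p\leq q$, and $\lambda(X)\geq m(m-1)/4$ for $\SL_m(\R)$ with $m\geq3$.
\end{lem}
\begin{proof}
Decompose $L^2(\Gamma\bs G)$ into irreducible representations. It is enough to bound $\lambda$ from below when $v$ is a $K$-fixed unit vector in a non-trivial irreducible unitary representation and $\sum X_{ij}^2v=-\lambda v$. Note that $\lambda=\sum\|X_{ij}v\|^2>0$.

Put $T_{ijkl}=X_{ij}X_{kl}v$. The operators $X_{ij}$ are skew-adjoint and their commutators annihilate $v$. Hence $T_{ijkl}=T_{klij}$, and $ABCv=BACv+[[A,B],C]v$ for any three of them. With \eqref{eq-brackets}, this gives
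\begin{align*}
\sum\|T_{ijkl}\|^2&=-\sum\langle X_{kl}X_{ij}X_{kl}v,X_{ij}v\rangle=\lambda^2+a\lambda,\\
\sum\langle T_{ijkl},T_{ilkj}\rangle&=-\sum\langle X_{il}X_{ij}X_{kl}v,X_{kj}v\rangle=\sum_{i,k}\Big\|\sum_jT_{ijkj}\Big\|^2+b\lambda.
\end{align*}
Set $p=m$ in the case of $\SL_m(\R)$. By the Cauchy--Schwarz inequality, the terms with $i=k$ contribute at least $\lambda^2/p$ to the last sum of squares. Subtracting, we get
\[\frac12\sum\|T_{ijkl}-T_{ilkj}\|^2\leq\Big(1-\frac1p\Big)\lambda^2-(b-a)\lambda.\]
For $\SO(p,q)$ we have $b-a=(p-1)(q-2)$, so $\lambda\geq p(q-2)$.

For $\SL_m(\R)$ the left side is at least $\sum_{i\neq k}\|T_{iikk}-T_{ikki}\|^2$. Since $\sum_iX_{ii}=0$, the vectors $T_{iikk}-T_{ikki}$ with $i\neq k$ add up to $\lambda v$. So the left side is at least $\lambda^2/(m(m-1))$. As $b-a=m(m-2)/4$, we get $\frac{m-2}{m-1}\lambda\geq\frac{m(m-2)}4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt-stationary}]
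Parts (2) and (3) follow from \eqref{eq-mass}, Proposition \ref{prop-gauss} and Lemma \ref{lem-gap}. The inequality $p-1<\frac{p(q-2)}{p+q-2}$ is equivalent to $q>p^2-p+2$, and optimality was explained in Section \ref{sec-range}.

For (1), take $\eps$ from Proposition \ref{prop-field} with $T=1$, and suppose that $|S|\leq\eps\vol(M)$. We get a bounded vector field $Y$ with $\dv_WY\leq-c$ along $S$ for all $W$ of codimension $d$. Since $V$ has finite mass, multiplying $Y$ by a slowly varying cutoff function gives a compactly supported field with negative first variation. This contradicts stationarity. So $|S|>\eps\vol(M)$, and \eqref{eq-mass} finishes the proof.
\end{proof}

\begin{thebibliography}{BBBS26}

\bibitem[BBBS26]{BBBS} S. Bader, S. Bader, U. Bader and R. Sauer, \emph{Fixed point properties and cohomology of Banach representations of arithmetic groups}, arXiv:2609.24951.

\bibitem[BS24]{BS24} U. Bader and R. Sauer, \emph{Uniform waist inequalities in codimension two for manifolds with Kazhdan fundamental group}, Geom. Funct. Anal. (2026), arXiv:2407.19783.

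\bibitem[BS25]{BS25} U. Bader and R. Sauer, \emph{Higher property T and below-rank phenomena of lattices}, arXiv:2511.20192.

\bibitem[CMW23]{CMW} C. Connell, D. B. McReynolds and S. Wang, \emph{The natural flow and the critical exponent}, preprint, 2023.

\bibitem[Cor90]{Co} K. Corlette, \emph{Hausdorff dimensions of limit sets I}, Invent. Math. 102 (1990).

\bibitem[DKW18]{DKW} D. Dotterrer, T. Kaufman and U. Wagner, \emph{On expansion and topological overlap}, Geom. Dedicata 195 (2018).

\bibitem[DO80]{DO} A. Douady and J. Oesterl\'e, \emph{Dimension de Hausdorff des attracteurs}, C. R. Acad. Sci. Paris 290 (1980).

\bibitem[Ebe96]{Eb} P. Eberlein, \emph{Geometry of nonpositively curved manifolds}, University of Chicago Press, 1996.

\bibitem[EK24]{EK} S. Evra and T. Kaufman, \emph{Bounded degree cosystolic expanders of every dimension}, J. Amer. Math. Soc. 37 (2024).

\bibitem[FL24]{FL24} M. Fr\k{a}czyk and B. Lowe, \emph{Minimal submanifolds and waists of locally symmetric spaces}, arXiv:2412.01510.

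\bibitem[FL26]{FL26} M. Fr\k{a}czyk and B. Lowe, \emph{Minimal submanifolds and waists of locally symmetric spaces}, arXiv:2609.40200.

\bibitem[Gro83]{Gr83} M. Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. 18 (1983).

\bibitem[Gro10]{Gr10} M. Gromov, \emph{Singularities, expanders and topology of maps. Part 2}, Geom. Funct. Anal. 20 (2010).

\bibitem[GJT98]{GJT} Y. Guivarc'h, L. Ji and J. C. Taylor, \emph{Compactifications of symmetric spaces}, Birkh\"auser, 1998.

\bibitem[HK78]{HK} E. Heintze and H. Karcher, \emph{A general comparison theorem with applications to volume estimates for submanifolds}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).

\bibitem[Ish95]{Is} H. Ishii, \emph{On the equivalence of two notions of weak solutions, viscosity solutions and distribution solutions}, Funkcial. Ekvac. 38 (1995).

\bibitem[KKL16]{KKL} T. Kaufman, D. Kazhdan and A. Lubotzky, \emph{Isoperimetric inequalities for Ramanujan complexes and topological expanders}, Geom. Funct. Anal. 26 (2016).

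\bibitem[Kos69]{Ko} B. Kostant, \emph{On the existence and irreducibility of certain series of representations}, Bull. Amer. Math. Soc. 75 (1969).

\bibitem[LMM16]{LMM} A. Lubotzky, R. Meshulam and S. Mozes, \emph{Expansion of building-like complexes}, Groups Geom. Dyn. 10 (2016).

\bibitem[Mat62]{Ma} Y. Matsushima, \emph{On the first Betti number of compact quotient spaces of higher-dimensional symmetric spaces}, Ann. of Math. 75 (1962).

\bibitem[Mon10]{Mo} N. Monod, \emph{On the bounded cohomology of semi-simple groups, $S$-arithmetic groups and products}, J. Reine Angew. Math. 640 (2010).

\bibitem[Oh02]{Oh} H. Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. 113 (2002).

\bibitem[Sim83]{Si} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem[Spe77]{Sp} J. Spencer, \emph{Asymptotic lower bounds for Ramsey functions}, Discrete Math. 20 (1977).

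\bibitem[Sul87]{Su} D. Sullivan, \emph{Related aspects of positivity in Riemannian geometry}, J. Differential Geom. 25 (1987).

\end{thebibliography}

\end{document}
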